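# The viscous shallow water limit of the free-surface Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The viscous Saint-Venant system is obtained formally from the free-surface Navier–Stokes equations in a layer of depth $\mathcal O(\varepsilon)$ over a slip bottom. We prove this limit in two and three dimensions, at fixed Reynolds and Froude numbers and without surface tension. The smooth initial data may have any size and any vertical shear. For small $\varepsilon$, the Navier–Stokes solution exists on every compact time interval on which the limit is smooth, and the error is $\mathcal O(\varepsilon)$ up to an initial layer. In two dimensions the solution is global, for waves of any amplitude, and the surface converges uniformly in time. The proofs combine uniform maximal regularity in Lagrangian coordinates with quadratic inequalities.

## 1. Introduction

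Flows in rivers and coastal seas are commonly computed from shallow water models, which retain only the depth and the depth-averaged velocity. The viscous model, cf. [12, 17], is meant to approximate the following problem. Let $d\in\{1,2\}$ and $\mathbb T=\mathbb R/\mathbb Z$, and let the fluid occupy
$$\mathcal D_\varepsilon(t)=\{(x,y):x\in\mathbb T^d,\ 0<y<\varepsilon h_\varepsilon(t,x)\}.$$
Its velocity $u=(u_H,u_y)$ and stress $S=\mu(\nabla u+\nabla u^T)-\pi\,\mathrm{Id}$ satisfy
$$
\left\{\begin{aligned}
&\partial_tu+u\cdot\nabla u=\operatorname{div}S-\tfrac g\varepsilon e,\quad \operatorname{div}u=0&&\text{in }\mathcal D_\varepsilon(t),\\
&Sn=0,\quad \varepsilon(\partial_th_\varepsilon+u_H\cdot\nabla h_\varepsilon)=u_y&&\text{on }y=\varepsilon h_\varepsilon,\\
&u_y=0,\quad\partial_yu_H=0&&\text{on }y=0.
\end{aligned}\right.\tag{NS}
$$
Here $e$ is the upward unit vector, $n$ is the normal, and $\mu,g>0$ are fixed.

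In the variable $z=y/\varepsilon$ the vertical viscosity is $\mu/\varepsilon^2$. One therefore expects $u_H\approx v(t,x)$, $u_y\approx-y\operatorname{div}v$ and $\pi\approx g(h-z)-2\mu\operatorname{div}v$. Integration over the depth then gives the viscous Saint-Venant system
$$
\left\{\begin{aligned}
&\partial_th+\operatorname{div}(hv)=0,\\
&h(\partial_tv+v\cdot\nabla v)+gh\nabla h=2\mu\operatorname{div}\big(h(Dv+(\operatorname{div}v)\mathrm{Id})\big),
\end{aligned}\right.\tag{SV}
$$
where $D$ is the symmetric gradient. We make this derivation rigorous and use it to construct large global solutions of (NS).

### 1.1. Literature on the two systems

The local theory of viscous free-surface flow goes back to Solonnikov [21] and Beale [2]. Global solutions near equilibrium were found by Beale [3] with surface tension, and by Hataya [15] and Guo and Tice [13] without it. For large data the boundary can touch itself in finite time, already in two dimensions [7].

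The analysis of (SV) rests largely on the entropy of Bresch and Desjardins [4]. For $d=1$, smooth solutions with positive depth are global, see Haspot [14] and Constantin, Drivas, Nguyen and Pasqualotto [8].

### 1.2. Literature on the shallow water approximation and our approach

For irrotational inviscid flow the approximation is well understood, cf. [1]. The derivations of (SV) by Gerbeau and Perthame [12] and Marche [17] are formal. Bresch and Noble [5, 6] and Ueno and Iguchi [23] justified long wave models for two-dimensional films on a no-slip incline, where the velocity profile is nearly parabolic. Stevenson and Tice [22] justified a shallow water limit for two-dimensional travelling bores. We are not aware of an earlier proof that (SV) is the limit of the initial value problem for (NS).

That thin domains allow large global solutions was discovered, for fixed boundaries, by Raugel and Sell [20]. Our strategy comes from Furukawa, Giga, Hieber, Hussein, Kashiwabara and Wrona [10, 11]. In [11] they treat, among other limits, a fixed layer whose rescaled vertical viscosity tends to infinity. They subtract the limit solution and a linear baroclinic correction, apply maximal regularity uniformly in the parameters, and close a quadratic inequality. A free surface requires three additions.

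First, the problem is quasilinear, and its linearization has variable coefficients. We measure stresses rather than forces, in norms for which maximal regularity and the product estimates are both uniform in $\varepsilon$.

Second, gravity has size $1/\varepsilon$. In Lagrangian coordinates, however, it is the divergence of a bounded stress that does not depend on the solution. It therefore drops out of the difference equation.

Third, the surface mode with wave number $k$ relaxes only at the rate $(1+\varepsilon|k|)^{-1}$. To reach infinite time we sum the norms over all modes and all unit time intervals. This follows the use of $L^1$-in-time estimates for free boundaries by Danchin, Hieber, Mucha and Tolksdorf [9].

### 1.3. Outline

Section 2 contains the rescaled, limit and difference equations. The spaces are introduced in Section 3 and the results are stated in Section 4. Sections 5 and 6 give the linear and non-linear estimates. Section 7 treats the limit system for large times, and Section 8 completes the proofs.

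## 2. Rescaling and the formal limit

### 2.1. Rescaled Navier–Stokes equations

Let $h_0\in C^\infty(\mathbb T^d)$ be positive. After changing $\varepsilon$ and $g$ by a constant factor, we may assume that its mean is one. Let $v_0$ be smooth on $\{0\le z\le h_0(x)\}$. The initial data are
$$h_\varepsilon(0)=h_0,\qquad u(0,x,y)=(v_0,\varepsilon w_0)(x,y/\varepsilon),\qquad w_0=-\int_0^z\operatorname{div}_xv_0.\tag{2.1}$$

By Moser's theorem [18] there is a smooth diffeomorphism $\Phi_0$ of $\mathbb T^d$, isotopic to the identity, with $\rho_0\det\nabla\Phi_0=1$, where $\rho_0=h_0\circ\Phi_0$. Set
$$\nabla_\varepsilon=(\nabla_x,\varepsilon^{-1}\partial_z),\qquad X_0(x,z)=(\Phi_0(x),\varepsilon z\rho_0(x)),\qquad U_0=u(0)\circ X_0.$$
Then $\det\nabla_\varepsilon X_0=1$. Let $X=(X_H,X_z)$ be the particle map starting from $X_0$, and let $U=(V,W)=u\circ X$ and $p=\pi\circ X$.

We extend all functions to $\Omega=\mathbb T^d\times(-1,1)$ by reflection. Pressures and horizontal components are even in $z$, and vertical components are odd. The diagonal blocks of matrices are even and the off-diagonal blocks odd. These parities encode the bottom conditions and are imposed throughout, also on test functions.

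We use $(\nabla U)_{ij}=\partial_jU_i$, and the divergence acts on rows. Define
$$\langle\operatorname{Div}G,\varphi\rangle=-\int_\Omega G:\nabla_\varepsilon\varphi,\qquad\varphi\in H^1(\Omega).$$
Thus $f+\operatorname{Div}G=0$ includes the boundary condition $Ge=0$ at $z=\pm1$. With
$$P_A(U,p)=\mu\big(\nabla_\varepsilon U\,A^T+A(\nabla_\varepsilon U)^T\big)A-pA,$$
the system (NS) becomes
$$
\left\{\begin{aligned}
&\partial_tU-\operatorname{Div}\big(P_A(U,p)+g(1-|z|)e\otimes e\big)=0,\qquad A:\nabla_\varepsilon U=0,\\
&A=\operatorname{cof}F,\quad F=\nabla_\varepsilon X,\quad \partial_tX=U,\quad (X,U)(0)=(X_0,U_0).
\end{aligned}\right.\tag{NS$_\varepsilon$}
$$
The constraint is equivalent to $\det F=1$. Piola's identity $\operatorname{div}_\varepsilon\operatorname{cof}\nabla_\varepsilon X=0$ holds whether or not the constraint does.

### 2.2. The limit equations

Let $(h,v)$ be a smooth solution of (SV) on $[0,T]$ with $h>0$ and
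$$h(0)=h_0,\qquad v(0)=\bar v_0:=h_0^{-1}\int_0^{h_0}v_0\,dz.\tag{2.2}$$
Let $\Phi$ be the flow of $v$ starting from $\Phi_0$, and set $\rho=h\circ\Phi$ and $\bar V=v\circ\Phi$. Then $\rho\det\nabla\Phi=1$ and
$$\partial_t\bar V=\operatorname{div}_x\big(N(\nabla\Phi)^{-T}\big),\qquad N=\big(2\mu Dv+(2\mu\operatorname{div}v-\tfrac g2h)\mathrm{Id}\big)\circ\Phi.\tag{2.3}$$
We write $F^0=\operatorname{diag}(\nabla\Phi,\rho)$ and $A^0=\operatorname{cof}F^0=\operatorname{diag}((\nabla\Phi)^{-T},1/\rho)$.

### 2.3. The approximate solution

With $\tau=t/\varepsilon^2$, set $U^a=U^s+U^b$ and
$$
U^s=(\bar V,\varepsilon z\partial_t\rho),\qquad U^b=\big(V^b(\tau,x,z),\varepsilon\exp(-\tau)w^b(x,z)\big),\qquad p^a=g\rho(1-|z|)+2\mu\frac{\partial_t\rho}\rho.
$$
The initial layer solves
$$\partial_\tau V^b=\mu\rho_0^{-2}\partial_z^2V^b,\qquad\partial_zV^b|_{z=0,1}=0.\tag{2.4}$$
The functions $V^b(0)$ and $w^b$ are determined by $U^a(0)=U_0$. They are smooth on $\mathbb T^d\times[0,1]$ and independent of $\varepsilon$. Moreover, $V^b(0)$ has vertical mean zero and $w^b(x,0)=0$. Finally, set $F^a=\nabla_\varepsilon(X_0+\int_0^tU^a)$ and $A^a=\operatorname{cof}F^a$.

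### 2.4. The difference equation

We look for the solution in the form $(U_\varepsilon,p_\varepsilon)=(U^a,p^a)+\mathbf y$, where $\mathbf y=(U,p)$ and $U(0)=0$. Let $\mathcal N(\mathbf y)$ be the pair of left-hand sides in the first line of (NS$_\varepsilon$). It is a polynomial in $\mathbf y$. If $\mathcal L$ is its linear part and $\mathcal Q$ its part of degree at least two, we have to solve
$$\mathcal L\mathbf y=-\mathcal N(0)-\mathcal Q(\mathbf y).\tag{Diff$_\varepsilon$}$$
Here $\mathcal L=L_{A^a}+\mathcal M$, where
$$L_A(U,p)=\big(\partial_tU-\operatorname{Div}P_A(U,p),\ A:\nabla_\varepsilon U\big),$$
$$\mathcal M\mathbf y=\frac d{ds}\Big|_{s=0}L_{A^a+sB}(U^a,p^a),\qquad B=\operatorname{cof}'(F^a)\Big[\int_0^t\nabla_\varepsilon U\Big].$$
Differentiating Piola's identity gives $\operatorname{div}_\varepsilon B=0$.

## 3. Function spaces

Constants in $\lesssim$ never depend on $\varepsilon\in(0,1]$ or on the wave number. In Lemmas 3.1, 3.2 and 6.3 and Propositions 5.1 and 5.3 they depend at most on $\mu$ and $g$. Elsewhere they may also depend on $T$ and the data.

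### 3.1. Maximal regularity spaces

We expand in Fourier series in $x$. On the mode $k$, the operator $\nabla_\varepsilon$ acts as $\nabla_k=(ik,\varepsilon^{-1}\partial_z)$, and $\operatorname{div}_k,\Delta_k,D_k$ are defined accordingly. Let $\|\cdot\|$ and $(\cdot,\cdot)$ refer to $L^2=L^2(-1,1)$. Put $m=1+\varepsilon|k|$ and
$$\|G\|_{H^1_k}=m\|G\|+\|\partial_zG\|,\qquad\|r\|_{H_k^{-1}}=\sup\{|(r,\psi)|:\psi\in H^1_0,\ \|\nabla_k\psi\|\le1\}.$$
Then
$$\|r\|_{H^{-1}_k}\lesssim\varepsilon\|r\|,\qquad\|\operatorname{div}_kR\|_{H_k^{-1}}\le\|R\|,\qquad\sup_z|G|^2\lesssim\|G\|(\|G\|+\|\partial_zG\|)\le m^{-1}\|G\|_{H^1_k}^2.\tag{3.1}$$

For a function $\phi$ on $I=(t_0,t_1)$, extended by zero to the left, let
$$[\phi]^2=\int_{-\infty}^{t_1}\int_{-\infty}^{t_1}\frac{|\phi(t)-\phi(s)|^2}{|t-s|^{3/2}}\,ds\,dt.$$
With time norms taken over $I$, define
$$
\begin{aligned}
\|G\|_{\mathbb G_k}&=\|G\|_{L^2H^1_k}+\varepsilon^{1/2}[G|_{z=1}],\\
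\|B\|_{\mathbb M_k}&=\|B\|_{L^\infty H^1_k}+\varepsilon\|\partial_tB\|_{L^2H^1_k},\\
\|U\|_{\mathbb U_k}&=\|U\|_{L^\infty L^2}+\varepsilon\|\partial_tU\|_{L^2L^2}+\|\nabla_kU\|_{\mathbb G_k},\\
\|r\|_{\mathbb D_k}&=\|r\|_{L^2H^1_k}+\varepsilon\|\partial_tr\|_{L^2H_k^{-1}},\\
\|\ell\|_{\mathbb F_k}&=\inf\{\|f\|_{L^1L^2}+\varepsilon\|f\|_{L^2L^2}+\|G\|_{\mathbb G_k}:\ell=f+\operatorname{Div}G\}.
\end{aligned}
$$
These measure stresses, coefficients, velocities, divergences and forces, respectively. The Banach spaces $\mathbb G,\mathbb M,\mathbb U,\mathbb D,\mathbb F$ are obtained by summation, for instance $\|G\|_{\mathbb G}=\sum_{k\in2\pi\mathbb Z^d}\|G_k\|_{\mathbb G_k}$. Elements of $\mathbb M$ are continuous. Set
$$\mathbb E_1(I)=\{(U,p)\in\mathbb U\times\mathbb G:U(t_0)=0\},\qquad\mathbb E_0(I)=\{(\ell,r)\in\mathbb F\times\mathbb D:r(t_0)=0\}.$$

We use two standard facts about $H^{1/4}$. After even reflection at $t_1$, the quantity $[\phi]^2$ is comparable to $\int|\lambda|^{1/2}|\hat\phi(\lambda)|^2d\lambda$. Also, multiplication by the indicator of an interval is bounded for $[\cdot]$. Hence restriction to subintervals is bounded on all these spaces, and elements of $\mathbb E_0$ and $\mathbb E_1$ can be extended by zero to the left and by reflection to the right. The bounds are absolute.

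### 3.2. Products and traces

**Lemma 3.1.** *One has*

(a) $\|BB'\|_{\mathbb M}\lesssim\|B\|_{\mathbb M}\|B'\|_{\mathbb M}$ *and* $\|BG\|_{\mathbb G}\lesssim\|B\|_{\mathbb M}\|G\|_{\mathbb G}$;

(b) $\|B:\nabla_\varepsilon U\|_{\mathbb D}\lesssim(\|B\|_{\mathbb M}+\varepsilon\|\operatorname{div}_\varepsilon B\|_{\mathbb M})\|U\|_{\mathbb U}$;

(c) $\|\int_{t_0}^tG\|_{\mathbb M}\lesssim(|I|^{1/2}+\varepsilon)\|G\|_{\mathbb G}$.

*Proof.* The weight $m$ is subadditive and $H^1_k\subset L^\infty$. Hence $\|B_lG_k\|_{H^1_{k+l}}\lesssim\|B_l\|_{H^1_l}\|G_k\|_{H^1_k}$. For the traces, extend $b$ constantly to the left. Use $|b(t)-b(s)|\le|t-s|^{1/2}\|b'\|_{L^2}$ for $|t-s|\le\varepsilon^2$, and the supremum of $b$ otherwise. This gives
$$\varepsilon^{1/2}[b\phi]\lesssim(\|b\|_{L^\infty}+\varepsilon\|b'\|_{L^2})(\|\phi\|_{L^2}+\varepsilon^{1/2}[\phi]).$$
Summation over $k$ and $l$ proves (a).

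For (b), write $B:\nabla_\varepsilon U=\operatorname{div}_\varepsilon(B^TU)-(\operatorname{div}_\varepsilon B)\cdot U$. Then use (a), (3.1) and
$$\varepsilon\|\partial_t(B_lU_k)\|_{L^2L^2}\le\varepsilon\|\partial_tB_l\|_{L^2L^\infty}\|U_k\|_{L^\infty L^2}+\varepsilon\|B_l\|_{L^\infty L^\infty}\|\partial_tU_k\|_{L^2L^2}.$$
Part (c) is the Cauchy–Schwarz inequality. ∎

**Lemma 3.2.** *If $I$ is bounded and $U(t_0)=0$, then*

(a) $\varepsilon^{1/2}[\nabla_kU|_{z=1}]\lesssim\varepsilon\|\partial_tU\|_{L^2L^2}+\|\nabla_kU\|_{L^2H^1_k}$;

(b) $\|U\|_{\mathbb G_k}+\|U\|_{\mathbb D_k}\lesssim(|I|^{1/2}+\varepsilon)\|U\|_{\mathbb U_k}$.

*Proof.* Reflect, take the Fourier transform in time, and put $s=\varepsilon|\lambda|^{1/2}$. By (3.1),
$$s|\hat G(1)|^2\lesssim s^2\|\hat G\|^2+\|\hat G\|_{H^1_k}^2.$$
For (a) take $G=\nabla_kU$. The interpolation inequality $\|\partial_zU\|^2\lesssim\|U\|(\|\partial_zU\|+\|\partial_z^2U\|)$ gives $s^2\|\nabla_k\hat U\|^2\lesssim\varepsilon|\lambda|\|\hat U\|\|\nabla_k\hat U\|_{H^1_k}$. For (b) take $G=U$, and use (3.1), $s^2\le1+\varepsilon^4\lambda^2$ and $\|U\|_{H^1_k}\le\|U\|+2\varepsilon\|\nabla_kU\|$. ∎

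**Lemma 3.3.** *Let $K=\varepsilon^{-1}(\partial_zV^b,0)\otimes e$. On $(0,T)$,*
$$\|U^s\|_{\mathbb U}+\|U^b\|_{\mathbb U}+\|p^a\|_{\mathbb G}\lesssim1,\qquad\|\nabla_\varepsilon U^b-K\|_{\mathbb G}\lesssim\varepsilon,$$
$$\|F^a-F^0\|_{\mathbb M}+\|A^a-A^0\|_{\mathbb M}+\varepsilon\|\operatorname{div}_\varepsilon(A^a-A^0)\|_{\mathbb M}\lesssim\varepsilon.$$

*Proof.* We have
$$V^b=\sum_{n\ge1}a_n(x)\exp(-\mu\pi^2n^2\tau/\rho_0^2)\cos(n\pi z),\qquad\partial_x^\alpha a_n=\mathcal O(n^{-2}).$$
So for some $c>0$, each $\exp(c\tau)\partial_x^\alpha V^b$ is bounded in $L^2_\tau H^2_z\cap H^1_\tau L^2_z$, uniformly in $x$. Its trace at $z=1$ lies in $H^{1/4}_\tau$, and the trace of its $z$-derivative vanishes. The substitution $t=\varepsilon^2\tau$ produces a factor $\varepsilon$ in both parts of the $\mathbb G_k$-norm, and a factor $\varepsilon^2$ in time integrals. Smoothness in $x$ allows summation over $k$.

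This gives the bounds on $U^b$, and also $\|\int_0^t\nabla_\varepsilon U^b\|_{\mathbb M}\lesssim\varepsilon$. The remaining part of $F^a-F^0$ is $\varepsilon z\,e\otimes(\nabla\rho,0)$. The bounds on $A^a$ follow from Lemma 3.1(a) and $\operatorname{div}_\varepsilon A^a=0$. Those on $U^s$ and $p^a$ are immediate. ∎

## 4. Main results

A *strong solution* on $(0,T)$ is a solution $(U_\varepsilon,p_\varepsilon)\in\mathbb U\times\mathbb G$ of (NS$_\varepsilon$). In particular, $U_\varepsilon\in H^1_tL^2\cap L^2_tH^2$ and $\nabla U_\varepsilon\in L^2_tC(\overline\Omega)$. A solution is *global* if it is strong on every bounded interval.

We first record what is needed about the one-dimensional limit. Part (a) is known [8, 14].

**Proposition 4.1** (Global existence for (SV)). *Let $d=1$.*

(a) *The smooth solution of (SV), (2.2) is global, with $h>0$.*

(b) *One has $h(t)\to1$ uniformly as $t\to\infty$. If $\int h_0\bar v_0=0$, there are $t_n\to\infty$ such that, on the intervals $(t_n,t_n+1)$,*
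$$\|\rho-1\|_{L^\infty H^1}+\|\bar V\|_{L^2H^2}+\|\partial_t\bar V\|_{L^2L^2}\to0.$$

**Theorem 4.2** (Convergence for $\varepsilon\to0$). *Let $d\in\{1,2\}$ and $T<\infty$, and let the data be as in (2.1). Suppose that (SV), (2.2) has a smooth solution on $[0,T]$ with $h>0$. Then there are $\varepsilon_0,C>0$ such that the following holds for $\varepsilon\le\varepsilon_0$.*

(a) *The system (NS$_\varepsilon$) has a unique strong solution on $(0,T)$. Each $X(t)$ is a $C^1$-diffeomorphism of $\mathbb T^d\times[0,1]$ onto a layer $\overline{\mathcal D_\varepsilon(t)}$, so that $u_\varepsilon=U_\varepsilon\circ X^{-1}$ solves (NS).*

(b) *One has $\|U_\varepsilon-U^a\|_{\mathbb U}+\|p_\varepsilon-p^a\|_{\mathbb G}\le C\varepsilon$. For $t\le T$,*
$$\|h_\varepsilon(t)-h(t)\|_{L^\infty}\le C\varepsilon,\qquad\Big(\frac1\varepsilon\int_{\mathcal D_\varepsilon(t)}|u_\varepsilon-(v,0)|^2\Big)^{1/2}\le C\varepsilon+C\exp\Big(-\frac t{C\varepsilon^2}\Big).$$

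**Theorem 4.3** (Large global solutions). *Let $d=1$. For all data as in (2.1) there is $\varepsilon_0>0$ such that the following holds.*

(a) *For $\varepsilon\le\varepsilon_0$ the system (NS$_\varepsilon$) has a unique global strong solution. The surface remains a $C^1$-graph, and $h_\varepsilon(t)\to1$ uniformly as $t\to\infty$.*

(b) *One has $\sup_{t\ge0}\|h_\varepsilon(t)-h(t)\|_{L^\infty}\to0$ as $\varepsilon\to0$.*

**Remark 4.4** (Comparison and scope). Unlike in [3, 13, 15], the data are not assumed to be near rest: $\max h_0/\min h_0$ and the size of $v_0$ are arbitrary. Unlike in [5, 6, 22, 23], Theorem 4.2 includes three-dimensional flows, and no vertical profile is prescribed. The initial stress need not satisfy any compatibility condition.

We do not treat friction, topography or surface tension. Nor do we treat the regime of [12] in which $\mu$ tends to zero with $\varepsilon$.

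## 5. Linear estimates

### 5.1. Uniform maximal regularity for the scaled Stokes equations

For a single mode, consider
$$\partial_tU-\operatorname{Div}(2\mu D_kU-p\,\mathrm{Id})=f+\operatorname{Div}G,\qquad\operatorname{div}_kU=r,\qquad U(t_0)=0.\tag{5.1}$$
Set $\omega_k=\varepsilon+|k|^{-1}$ for $k\neq0$, and $\omega_0=\varepsilon$.

**Proposition 5.1.** *Let $k\in\mathbb R^d$ and $\varepsilon>0$, let $I$ be bounded, and let $r(t_0)=0$. Then (5.1) has a unique solution, and*
$$\|U\|_{\mathbb U_k}+\|p\|_{\mathbb G_k}\lesssim\|f\|_{L^1L^2}+\varepsilon\|f\|_{L^2L^2}+\|G\|_{\mathbb G_k}+\|r\|_{\mathbb D_k}.$$
*If $k\neq0$, or if $k=0$ and $\int f_H\,dz=0$, then $\|U\|\lesssim\omega_k\|\nabla_kU\|$, and the two norms of $f$ may be replaced by $\omega_k\|f\|_{L^2L^2}$.*

*Proof. Step 1 (Korn's inequality).* We claim that $\|\nabla_kU\|\lesssim\|D_kU\|$. The diagonal blocks of $D_kU$ control $|k|\|V\|$ and $\varepsilon^{-1}\|\partial_zW\|$. The off-diagonal block controls $\varepsilon^{-1}\partial_zV+ikW$. Since $W$ is odd, $\|W\|\lesssim\|\partial_zW\|$, which proves the claim for $\varepsilon|k|\le1$.

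For $\varepsilon|k|\ge1$, (3.1) gives $|V(1)|^2+|W(1)|^2\lesssim\varepsilon|k|^{-1}\|D_kU\|\|\nabla_kU\|$. Integration by parts then yields $|(\varepsilon^{-1}\partial_zV,ikW)|\lesssim\|D_kU\|\|\nabla_kU\|$. The claim follows by expanding the square of the off-diagonal block.

*Step 2 (Reduction to $r=0$).* For $\psi\in H^2\cap H^1_0$ one has
$$\|\nabla_k^2\psi\|=\|\Delta_k\psi\|,\qquad\|\nabla_k\psi\|\lesssim\frac\varepsilon m\|\Delta_k\psi\|,\qquad\|\psi\|_{H^1_k}\lesssim\varepsilon\|\nabla_k\psi\|.\tag{5.2}$$
Solve $\Delta_k\psi=r$ in this space, and put $U^1=\nabla_k\psi$ and $p^1=-\partial_t\psi$. Then
$$\|\partial_tU^1\|=\|\partial_tr\|_{H_k^{-1}},\qquad\|U^1\|\lesssim\varepsilon\|r\|,\qquad\|\nabla_kU^1\|_{H^1_k}\lesssim\|r\|_{H^1_k}.$$
With Lemma 3.2(a) this gives $\|U^1\|_{\mathbb U_k}+\|p^1\|_{\mathbb G_k}\lesssim\|r\|_{\mathbb D_k}$. Since $p^1(\pm1)=0$, we have $\partial_tU^1+\operatorname{Div}(p^1\mathrm{Id})=0$. Subtracting $(U^1,p^1)$ therefore only adds $2\mu D_kU^1$ to $G$.

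*Step 3 (Energy).* Let $r=0$. Lions' theorem gives a unique variational solution in the solenoidal subspace of $H^1$, with
$$\|U\|_{L^\infty L^2}+\|\nabla_kU\|_{L^2L^2}\lesssim\|f\|_{L^1L^2}+\|G\|_{L^2L^2}.$$
For $k=0$ the vertical mean of $V$ is the time integral of the mean of $f_H$. So under the additional hypothesis, $\|U\|\lesssim\omega_k\|\nabla_kU\|$, and $\|f\|_{L^1L^2}$ can be replaced by $\omega_k\|f\|_{L^2L^2}$. For $\varepsilon|k|\ge1$ we use $|(f,U)|\le|k|^{-1}\|f\|\|\nabla_kU\|$ and obtain
$$m\|\nabla_kU\|_{L^2L^2}\lesssim\varepsilon\|f\|_{L^2L^2}+m\|G\|_{L^2L^2}.$$
Thus $m\nabla_kU$ is controlled for every $k$.

*Step 4 (Time derivative).* Extend the data by reflection and by zero, and solve on $\mathbb R$. If $k=0$, first subtract the vertical mean, whose derivative is controlled by $f$. Then $U\in L^2(\mathbb R;H^1)$. Put $s=\varepsilon|\lambda|^{1/2}$ and $E^2=|\lambda|\|\hat U\|^2+\|\nabla_k\hat U\|^2$. Testing with $\hat U$ gives
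$$E^2\lesssim|(\hat f,\hat U)|+|(\hat G,\nabla_k\hat U)|.$$
For $s\le1$ this yields $sE\lesssim\varepsilon\|\hat f\|+\|\hat G\|$.

For $s\ge1$, integrate the last term by parts. Since $\|\hat U\|\le\varepsilon E/s$ and $|\hat U(1)|\lesssim\varepsilon s^{-1/2}E$, we get
$$sE\lesssim\varepsilon\|\hat f\|+\|\hat G\|_{H^1_k}+s^{1/2}|\hat G(1)|.$$
As $\varepsilon|\lambda|\|\hat U\|\le sE$, Plancherel's theorem bounds $\varepsilon\|\partial_tU\|_{L^2L^2}$.

*Step 5 (Pressure and normal derivatives).* The pressure exists and is unique because $\operatorname{div}_k$ maps the test space onto the even functions in $L^2$. Test with $\nabla_k\psi$, where $\Delta_k\psi=p$ and $\psi(\pm1)=0$. The time derivative drops out, and (5.2) gives
$$m\|p\|\lesssim m\|\nabla_kU\|+m\|G\|+\varepsilon\|f\|.$$
The constraint gives $\varepsilon^{-1}\partial_z^2W=-ik\cdot\partial_zV$. The horizontal and vertical equations then give $\varepsilon^{-1}\partial_z^2V$ and $\partial_zp$. Hence
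$$\|\partial_z\nabla_kU\|+\|\partial_zp\|\lesssim\varepsilon\|\partial_tU\|+m\|\nabla_kU\|+m\|p\|+\varepsilon\|f\|+\|G\|_{H^1_k}.$$
Lemma 3.2(a) controls the trace of $\nabla_kU$. Finally, $p=2\mu\varepsilon^{-1}\partial_zW+G_{zz}$ at $z=1$. ∎

### 5.2. The linearized difference equation

**Proposition 5.2.** *For small $\varepsilon$ and all $t\le T$, the operator $\mathcal L:\mathbb E_1(0,t)\to\mathbb E_0(0,t)$ is invertible, and $\|\mathcal L^{-1}\|\lesssim1$.*

*Proof.* We localize in the usual way, cf. [19], keeping track of $\varepsilon$. By Lemma 3.1, for $A,A'$ in a bounded subset of $\mathbb M$,
$$\|L_A-L_{A'}\|_{\mathbb E_1\to\mathbb E_0}\lesssim\|A-A'\|_{\mathbb M}+\varepsilon\|\operatorname{div}_\varepsilon(A-A')\|_{\mathbb M}.\tag{5.3}$$
Let $I=(t_0,t_1)\subset(0,T)$ with $|I|\le1$, and let $A_*=A^0(t_0,\cdot)$.

*Step 1 (Constant coefficients).* For the constant matrix $A=A_*(x_0)$, the operator $L_A$ is that of (5.1) with $(k,\varepsilon)$ replaced by $((\nabla\Phi)^{-T}k,\varepsilon\rho)$, evaluated at $(t_0,x_0)$. The corresponding norms are uniformly equivalent. So $L_A$ has a uniformly bounded inverse.

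*Step 2 (Dependence on $x$).* Choose a smooth partition $\sum_j\chi_j^2=1$ subordinate to balls of radius $\vartheta$ with centres $x_j$. Let $\tilde\chi_j$ be rescaled copies of a fixed cut-off, equal to one on these balls. Put
$$A_j=A_*(x_j)+\tilde\chi_j(A_*-A_*(x_j)).$$
The second term has the form $\vartheta\psi((x-x_j)/\vartheta)$, where $\psi$ has fixed support and is bounded in $C^{d+1}$. Its Fourier coefficients therefore have $\ell^1$-norm $\mathcal O(\vartheta)$. Its contribution to (5.3) is at most $C\vartheta+C_\vartheta\varepsilon$. Fix $\vartheta$ small. For small $\varepsilon$, Step 1 and a Neumann series then give uniform bounds for all $L_{A_j}^{-1}$.

Multiplication by $\chi_j$ is uniformly bounded on $\mathbb E_1$, by Lemmas 3.1(a) and 3.2(b). It is also uniformly bounded on $\mathbb E_0$. Indeed, $\chi\operatorname{Div}G=\operatorname{Div}(\chi G)-G\nabla_\varepsilon\chi$, and the norms of $H^{-1}_{k+l}$ and $H^{-1}_k$ differ by at most a factor $C(1+\varepsilon|l|)$.

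The commutator $[L_{A_j},\chi_j](U,p)$ has the form $(f+\operatorname{Div}G,r)$. Here $G$ and $r$ are products of $U$ with smooth functions of $x$, and $f$ is such a product with $(\nabla_\varepsilon U,p)$. By Lemma 3.2(b) and the definition of $\mathbb F$, the commutator has norm $\mathcal O(|I|^{1/2}+\varepsilon)$.

For $R=\sum_j\chi_jL_{A_j}^{-1}\chi_j$ we have
$$L_{A_*}R=1+\sum_j[L_{A_j},\chi_j]L_{A_j}^{-1}\chi_j,\qquad RL_{A_*}=1-\sum_j\chi_jL_{A_j}^{-1}[L_{A_j},\chi_j].$$
So $L_{A_*}$ is invertible for small $|I|$ and $\varepsilon$, with a bound independent of both and of $t_0$.

*Step 3 (Dependence on time).* Consider functions vanishing for $t\le t_0$. On $I$, (5.3) and Lemma 3.3 give $\|L_{A^a}-L_{A_*}\|\lesssim|I|+\varepsilon$. The divergence-free matrix $B$ in $\mathcal M$ satisfies $\|B\|_{\mathbb M}\lesssim(|I|^{1/2}+\varepsilon)\|U\|_{\mathbb U}$. Hence $\|\mathcal M\|\lesssim|I|^{1/2}+\varepsilon$ by Lemmas 3.1 and 3.3. Thus $\mathcal L$ is uniformly invertible on such functions whenever $|I|\le\delta$, for some $\delta>0$ independent of $t_0$ and of small $\varepsilon$.

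*Step 4 (Continuation).* Suppose that $\mathcal L\mathbf y=\mathbf d$ has been solved on $(0,t_0)$ with a uniform bound, where $t_0\ge\delta$. Let $\zeta(t)$ be a cut-off equal to one for $t\le t_0-\delta/2$ and to zero near and after $t_0$. The commutator $[\mathcal L,\zeta]\mathbf y$ consists of $(\zeta'U,0)$ and $[\mathcal M,\zeta]\mathbf y$, so it is uniformly bounded.

Hence $\mathbf d-\mathcal L(\zeta\mathbf y)=(1-\zeta)\mathbf d-[\mathcal L,\zeta]\mathbf y$ is uniformly bounded and vanishes for $t\le t_0-\delta/2$. Step 3 extends the solution to time $t_0+\delta/2$. Finitely many steps prove existence and the bound. Uniqueness follows from Step 3 on successive intervals. ∎

### 5.3. The linearization at rest

Let $d=1$ and $I=(0,\infty)$. Choose $\theta\in C_c^\infty(-1,1)$ whose translates $\theta_n=\theta(\cdot-n)$ sum to one. For any of our norms, put
$$|||G|||=\sum_{n\ge0}\|\theta_nG\|.$$
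Let $\mathbb F^*$ be defined like $\mathbb F$, but with $\omega_k\|f\|_{L^2L^2}$ as the norm of $f$, and with $\int f_H\,dz=0$ required for $k=0$.

For functions on the surface, let
$$\|b\|_{\mathbb B_k}=m^{1/2}\|b\|_{L^2(I)}+\varepsilon^{1/2}[b],\qquad\langle\Gamma b,\varphi\rangle=\frac2\varepsilon\int_{\mathbb T}b\cdot\varphi(x,1)\,dx.$$
The function $\Psi=\cosh(\varepsilon kz)/\cosh(\varepsilon k)$ satisfies $\|\Psi\|\lesssim m^{-1/2}$ and $\|\Psi'\|\lesssim\varepsilon|k|m^{-1/2}$. Together with (3.1), this shows that $\mathbb B$ is the trace space of $\mathbb G$. In particular, traces of elements of $\mathbb M$ are multipliers of $\mathbb B$.

With $\tilde b=(z\Psi b_H,\Psi b_z)$ we have $\Gamma b=\varepsilon^{-1}\partial_z\tilde b-\operatorname{Div}(\tilde b\otimes e)$. Therefore
$$\|\Gamma b\|_{\mathbb F^*_k}\lesssim\|b\|_{\mathbb B_k}+(\varepsilon|k|)^{-1}\|b_H\|_{L^2(I)}.\tag{5.4}$$
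For $k=0$ this holds without the last term, provided that $b_H=0$.

Let $\Pi$ remove the mean in $x$. For $a=\Pi a$ and $r(0)=0$, consider
$$
\left\{\begin{aligned}
&\partial_tU-\operatorname{Div}P_{\mathrm{Id}}(U,q)+g\Gamma(\eta e)=\ell,\qquad\operatorname{div}_\varepsilon U=r,\\
&\partial_t\eta-\varepsilon^{-1}\Pi W|_{z=1}=a.
\end{aligned}\right.\tag{5.5}
$$

**Proposition 5.3.** *The system (5.5) with zero initial data has a solution, depending linearly on the data, such that*
$$|||U|||_{\mathbb U}+|||q|||_{\mathbb G}+|||\eta|||_{\mathbb B}\lesssim|||\ell|||_{\mathbb F^*}+|||r|||_{\mathbb D}+\sum_{n,k}m^{3/2}\|\theta_na_k\|_{L^2}.$$

*Proof.* It suffices to treat a single mode.

*Step 1 (No gravity).* Solve (5.1) with the data $(\theta_n\ell,\theta_nr)$. The solution vanishes for $t<n-1$. Multiplication by $\exp(c(t-n))$ adds the force $c\exp(c(t-n))U$. Since $\omega_k\le2$, the second part of Proposition 5.1 absorbs this force for a small $c>0$, on every bounded interval.

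So the solution multiplied by $\theta_j$ has norm at most $C\exp(-c(j-n))$ times that of the data. Summing over $j\ge n-1$ and over $n$ proves the estimate for (5.1). This settles $k=0$, where $\eta=0$.

*Step 2 (Relaxation of the surface).* Let $k\ne0$ and $w(U)=\varepsilon^{-1}W(1)$. Since $W$ is odd, (3.1) gives
$$|w(U)|\lesssim m^{-1/2}\|\nabla_kU\|\le m^{-3/2}\|\nabla_kU\|_{H^1_k}.$$
Subtracting the solution of Step 1, we may therefore assume that $\ell=0$ and $r=0$. Lions' theorem gives $(U,\eta)$ with
$$\langle\partial_tU,\varphi\rangle+2\mu(D_kU,D_k\varphi)+2g\eta\,\overline{w(\varphi)}=0,\qquad\eta'=w(U)+a,$$
for all solenoidal $\varphi$.

Let $\Xi=\sinh(\varepsilon kz)/\sinh(\varepsilon k)$ and $\varphi=(i\Xi'/k,\varepsilon\Xi)$. This field is solenoidal, $w(\varphi)=1$, and $\|\varphi\|+\|\nabla_k\varphi\|\lesssim m^{1/2}$. Using $\|U\|\le\|\nabla_kU\|$, we obtain
$$
\begin{aligned}
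\tfrac d{dt}\big(\|U\|^2+2g|\eta|^2\big)+4\mu\|D_kU\|^2&\le4g|a||\eta|,\\
\tfrac d{dt}\operatorname{Re}(U,\eta\varphi)+g|\eta|^2&\le Cm\|\nabla_kU\|^2+Cm^{1/2}|a|\|U\|.
\end{aligned}
$$
For a small fixed $\beta>0$, the quantity
$$\mathcal E=\|U\|^2+2g|\eta|^2+\beta m^{-1}\operatorname{Re}(U,\eta\varphi)$$
is comparable to $\|U\|^2+|\eta|^2$. By Korn's inequality,
$$\mathcal E'+2c\big(\|\nabla_kU\|^2+m^{-1}\mathcal E\big)\lesssim|a|\mathcal E^{1/2}.\tag{5.6}$$
Hence $\mathcal E(t)^{1/2}\lesssim\int_0^t\exp(-c(t-s)/m)|a(s)|\,ds$.

With $J_n=(n-1,n+1)\cap I$, it follows that $\sum_n\sup_{J_n}\mathcal E^{1/2}\lesssim m\|a\|_{L^1}$. Integrating (5.6) over $J_n$ also controls $w(U)$ in $L^2(J_n)$. Thus
$$|||\eta|||_{\mathbb B_k}\lesssim m^{1/2}\sum_n\|\eta\|_{H^1(J_n)}\lesssim m^{3/2}\sum_n\|\theta_na\|_{L^2}.$$
Finally, Step 1 with the force $-g\Gamma(\eta e)$, together with (5.4), gives the bounds on $U$ and $q$. ∎

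## 6. Non-linear estimates

### 6.1. The right-hand side of the difference equation

**Lemma 6.1.** *For $t\le T$ and $\mathbf y,\mathbf y'$ in the unit ball of $\mathbb E_1(0,t)$,*
$$\|\mathcal Q(\mathbf y)-\mathcal Q(\mathbf y')\|_{\mathbb E_0}\lesssim(\|\mathbf y\|_{\mathbb E_1}+\|\mathbf y'\|_{\mathbb E_1})\|\mathbf y-\mathbf y'\|_{\mathbb E_1}.$$

*Proof.* By Lemmas 3.1 and 3.3, the divergence-free matrix $A=\operatorname{cof}(F^a+\int_0^t\nabla_\varepsilon U)$ is uniformly bounded in $\mathbb M$. Consequently $P_A(U^a+U,p^a+p)$ is uniformly bounded in $\mathbb G$, and $A:\nabla_\varepsilon(U^a+U)$ in $\mathbb D$. The latter vanishes at $t=0$ by (2.1).

Both expressions are polynomials in $\mathbf y$ of degree at most $2d+1$. The bound on the unit ball therefore bounds their homogeneous parts and, by polarization, the associated multilinear maps. ∎

**Proposition 6.2.** *One has $\|\mathcal N(0)\|_{\mathbb E_0(0,T)}\lesssim\varepsilon$.*

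*Proof.* In the momentum equation we may replace $A^a$ by $A^0$, at the cost of a stress of size $\mathcal O(\varepsilon)$ in $\mathbb G$.

*Step 1 (Slow part).* Up to $\mathcal O(\varepsilon)$ in $\mathbb G$, we have $\nabla_\varepsilon U^s=\partial_tF^0$. The resulting stress $P^0$, including gravity, is block diagonal. Its vertical entry is
$$\rho^{-1}\big(2\mu\partial_t\rho/\rho-p^a\big)+g(1-|z|)=0.$$
Since $\partial_t\rho/\rho=-(\operatorname{div}v)\circ\Phi$, its horizontal block is
$$\big(N+g\rho(|z|-\tfrac12)\mathrm{Id}\big)(\nabla\Phi)^{-T}.$$
By (2.3), with $b=(g\operatorname{div}_x(\rho(\nabla\Phi)^{-T}),0)$,
$$\partial_tU^s-\operatorname{Div}P^0=\varepsilon z\,\partial_t^2\rho\,e-(|z|-\tfrac12)b=\varepsilon z\,\partial_t^2\rho\,e-\operatorname{Div}\Big(\varepsilon\frac{z|z|-z}2\,b\otimes e\Big).$$
This is $\mathcal O(\varepsilon)$ in $\mathbb F$.

*Step 2 (Initial layer).* By Lemma 3.3 we may replace $\nabla_\varepsilon U^b$ by $K$. The corresponding stress is $\mu\rho^{-2}K+\mu\rho^{-1}K^TA^0$. In the first term we may replace $\rho$ by $\rho_0$, because $\rho-\rho_0$ is $\varepsilon^2\tau$ times a smooth function. By (2.4), $\operatorname{Div}(\mu\rho_0^{-2}K)=(\partial_tV^b,0)$.

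What remains is the vertical part of $\partial_tU^b$ and the divergence of $\mu\rho^{-1}K^TA^0$, whose last column is zero. Both are forces $f$ of the form $\varepsilon^{-1}$ times a profile decaying exponentially in $\tau$. Hence $\sum_k(\|f_k\|_{L^1L^2}+\varepsilon\|f_k\|_{L^2L^2})\lesssim\varepsilon$.

*Step 3 (Constraint).* Let $A^s=\operatorname{cof}\nabla_\varepsilon(\Phi,\varepsilon z\rho)$. The determinant of this gradient is one, so $A^s:\nabla_\varepsilon U^s=0$. Therefore
$$A^a:\nabla_\varepsilon U^a=(A^a-A^s):\nabla_\varepsilon U^s+(A^a-A^0):\nabla_\varepsilon U^b+r^b,$$
where $r^b=(\nabla\Phi)^{-T}:\nabla_xV^b+\rho^{-1}\exp(-\tau)\partial_zw^b$. The first two terms are $\mathcal O(\varepsilon)$ in $\mathbb D$ by Lemma 3.1(b). By (3.1) and the layer bounds in the proof of Lemma 3.3,
$$\|r^b\|_{\mathbb D}\lesssim\sum_k\big(\|r^b_k\|_{L^2H^1_k}+\varepsilon^2\|\partial_tr^b_k\|_{L^2L^2}\big)\lesssim\varepsilon.\qquad∎$$

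### 6.2. The equations near rest

Let $d=1$. For a particle map $X$, put
$$Z=\varepsilon^{-1}X_z|_{z=1},\qquad\eta=\Pi Z,\qquad\varpi=\int_{\mathbb T}Z\,dx-\varepsilon^{-1}\operatorname{sgn}(z)X_z,\qquad q=p-g\varpi.$$
If $\det F=1$, then $A\nabla_\varepsilon\varpi=-\varepsilon^{-1}\operatorname{sgn}(z)e$. Also $\varpi=-\eta$ at $z=\pm1$. Integration by parts gives
$$\operatorname{Div}\big((1-|z|)e\otimes e-\varpi A\big)=-\Gamma(\eta Ae|_{z=1}).$$
Hence (NS$_\varepsilon$) is equivalent to the equations (5.5) with $a=0$ and $(\ell,r)=\mathcal Q_\infty(U,q,\eta)$, where
$$\mathcal Q_\infty=\Big(\operatorname{Div}(P_A-P_{\mathrm{Id}})(U,q)-g\Gamma b,\ -(A-\mathrm{Id}):\nabla_\varepsilon U\Big),\qquad b=\eta(A-\mathrm{Id})e|_{z=1}.$$
From $Z=\int_0^1F_{zz}\,dz$, $\varepsilon\partial_x\eta=F_{zx}|_{z=1}$ and (3.1), we obtain
$$\sum_km^{3/2}\|\eta_k\|_{L^\infty}\lesssim\|F-\mathrm{Id}\|_{\mathbb M}.\tag{6.1}$$

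Given an initial state $(X_*,U_*)$, let $\mathcal Y_R$ be the complete metric space of triples $\mathbf z=(U,q,\eta)$ on $(0,\infty)$ with the following properties: $U(0)=U_*$, the function $\eta$ is the one associated with $X=X_*+\int_0^tU$, and
$$|||\mathbf z|||:=|||U|||_{\mathbb U}+|||q|||_{\mathbb G}+|||\eta|||_{\mathbb B}\le R.$$

**Lemma 6.3.** *Let $\|\nabla_\varepsilon X_*-\mathrm{Id}\|_{\mathbb M}\le R\le1$. For $\mathbf z,\mathbf z'\in\mathcal Y_R$, in the summed norm of $\mathbb F^*\times\mathbb D$,*
$$|||\mathcal Q_\infty(\mathbf z)|||\lesssim R^2,\qquad|||\mathcal Q_\infty(\mathbf z)-\mathcal Q_\infty(\mathbf z')|||\lesssim R\,|||\mathbf z-\mathbf z'|||.$$

*Proof.* Apply Lemma 3.1(c) to each $\theta_n\nabla_\varepsilon U$. The primitive is constant beyond the support, so summation gives, on $(0,\infty)$,
$$\|A-\mathrm{Id}\|_{\mathbb M}\lesssim R,\qquad\|A-A'\|_{\mathbb M}\lesssim|||\mathbf z-\mathbf z'|||.$$
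Lemma 3.1(a) and (b), applied to $\theta_n\mathbf z$, now control the stress, the constraint and $|||b|||_{\mathbb B}$.

It remains to estimate the last term in (5.4). Here
$$b_H=-\eta F_{zx}|_{z=1}=-\tfrac\varepsilon2\partial_x(\eta^2).$$
So $b_H$ has mean zero, and by (6.1),
$$\sum_{k\ne0}(\varepsilon|k|)^{-1}\|\theta_n(b_H)_k\|_{L^2}\le\sum_k\|\theta_n(\eta^2)_k\|_{L^2}\lesssim R\|\theta_n\eta\|_{\mathbb B}.$$
For the difference, use $\eta^2-\eta'^2=(\eta+\eta')(\eta-\eta')$. ∎

## 7. The limit equations for large times

*Proof of Proposition 4.1.* We use the local theory of [8]: smooth periodic data with $h_0>0$ have a unique smooth solution, which can be continued as long as $h$ is bounded away from zero. By a Galilean transformation we may assume that $\int\bar V=\int h_0\bar v_0=0$. The equations read
$$\rho_t=-\rho^2\bar V_x,\qquad\bar V_t=(4\mu\rho^2\bar V_x)_x-g\rho\rho_x,\qquad\int\rho^{-1}=1.$$
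The Bresch–Desjardins velocity $Y=\bar V+4\mu\rho_x$ satisfies $Y_t=-g\rho\rho_x$. Testing with $\bar V$ and $Y$ gives
$$\mathcal H'+8\mu\int\big(\rho^2\bar V_x^2+g\rho\rho_x^2\big)=0,\qquad\mathcal H=\int\Big(\bar V^2+Y^2+2g\frac{(\rho-1)^2}\rho\Big).\tag{7.1}$$
Since $\rho$ takes the value one, $\|\rho-1\|_{L^\infty}\le\|\rho_x\|_{L^2}\lesssim\mathcal H^{1/2}$.

As in [14], write $g\rho\rho_x=g\rho(Y-\bar V)/(4\mu)$. The maximum principle and Grönwall's inequality bound $\bar V$ and $Y$ on bounded time intervals. Hence $(\partial_x\log h)\circ\Phi=\rho_x$ is bounded there. This proves (a).

By (7.1), the dissipation tends to zero along a sequence $t_n\to\infty$. At these times $(\rho^{3/2})_x\to0$ in $L^2$, so $\rho\to1$ uniformly. It follows that $(\rho-1,\bar V)(t_n)\to0$ in $H^1$. Since $\mathcal H$ is monotone, $\mathcal H(t)\to0$.

For large $t$, testing with $-\bar V_{xx}$ gives
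$$\tfrac d{dt}\|\bar V_x\|_{L^2}^2+c\|\bar V_{xx}\|_{L^2}^2\le C\mathcal H\big(1+\|\bar V_{xx}\|_{L^2}^2\big).$$
Absorb the last term and integrate over $(t_n,t_n+1)$. The equation then controls $\bar V_t$, which proves (b). ∎

## 8. Quadratic inequalities and proofs of the main results

### 8.1. A quadratic inequality

The following is a form of the continuity argument in [11, Section 8].

**Lemma 8.1.** *Let $C_0\ge1$ and $4C_0^2\varepsilon<1$. Let $\nu:[0,T]\to[0,\infty)$ be continuous with $\nu(0)=0$. If $\nu\le C_0(\varepsilon+\nu^2)$ wherever $\nu\le1$, then $\nu<2C_0\varepsilon$.*

*Proof.* The value $\nu=2C_0\varepsilon$ is less than one and violates the inequality. So it is never attained. ∎

### 8.2. Convergence on bounded intervals

*Proof of Theorem 4.2.* Let $\Lambda(\mathbf y)=-\mathcal L^{-1}(\mathcal N(0)+\mathcal Q(\mathbf y))$. By Propositions 5.2 and 6.2 and Lemma 6.1, there is $C_0\ge1$ such that
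$$\|\Lambda(\mathbf y)\|\le C_0(\varepsilon+\|\mathbf y\|^2),\qquad\|\Lambda(\mathbf y)-\Lambda(\mathbf y')\|\le C_0(\|\mathbf y\|+\|\mathbf y'\|)\|\mathbf y-\mathbf y'\|$$
on the unit ball of $\mathbb E_1(0,t)$, for every $t\le T$. If $4C_0^2\varepsilon<1$, then $\Lambda$ is a contraction of the ball of radius $2C_0\varepsilon$. This gives a solution and the first estimate in (b).

For any strong solution, $\nu(t)=\|\mathbf y\|_{\mathbb E_1(0,t)}$ is continuous with $\nu(0+)=0$, by dominated convergence. Lemma 8.1 places this solution in the same ball, which proves uniqueness.

By Lemmas 3.1–3.3, $F-F^0$ and $X_H-\Phi$ are uniformly $\mathcal O(\varepsilon)$. Thus each $X_H(t,\cdot,z)$ is a local diffeomorphism of degree one, hence a diffeomorphism of $\mathbb T^d$. So $X$ maps each level $z$ onto a graph. At a fixed horizontal position, the height of this graph has $z$-derivative $\varepsilon\det F/\det\nabla_xX_H>0$. This proves (a).

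Moreover,
$$h_\varepsilon(t,X_H(t,x,1))=\int_0^1F_{zz}\,dz=h(t,\Phi(t,x))+\mathcal O(\varepsilon),$$
which gives the estimate for $h_\varepsilon$. The estimate for $u_\varepsilon$ follows from $\det F=1$, the $L^\infty L^2$-part of the $\mathbb U$-norm, and the decay of $U^b$. ∎

### 8.3. Global existence

*Proof of Theorem 4.3.* By Galilean invariance, assume that $\int h_0\bar v_0=0$. Testing (NS$_\varepsilon$) with a constant horizontal vector shows that $\int_\Omega V_\varepsilon=0$ for all times.

*Step 1 (The solution comes close to rest).* Let $t_n$ be as in Proposition 4.1(b), and let $I_n=(t_n,t_n+1)$. For fixed $n$ and small $\varepsilon$, Theorem 4.2 allows us to define
$$\sigma=\|F(t_n)-\mathrm{Id}\|_{\mathbb M}+\|U_\varepsilon\|_{\mathbb U(I_n)}+\|q_\varepsilon\|_{\mathbb G(I_n)}.$$
We claim that
$$\lim_{n\to\infty}\limsup_{\varepsilon\to0}\sigma=0.\tag{8.1}$$

Up to errors that vanish with $\varepsilon$, we may replace $F$, $U_\varepsilon$ and $q_\varepsilon$ by $\operatorname{diag}(1/\rho,\rho)$, $U^s$ and $g\Pi\rho-2\mu\rho\bar V_x$. These functions are smooth, so all terms of the norms that carry a positive power of $\varepsilon$ disappear in the limit. The remaining terms are the sums over $k$ of
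$$|(\rho^{\pm1}-1)_k(t_n)|,\qquad\|(\bar V_x,\ \rho\bar V_x,\ \rho^2\bar V_x,\ \Pi\rho)_k\|_{L^2(I_n)},\qquad\|\bar V_k\|_{L^\infty(I_n)}.$$
For the last one, $\bar V_0=0$ and $\|\bar V_k\|_{L^\infty}\le C(|k|\|\bar V_k\|_{L^2}+|k|^{-1}\|\partial_t\bar V_k\|_{L^2})$. All three sums tend to zero by Cauchy–Schwarz and Proposition 4.1(b), since $H^1(\mathbb T)$ is an algebra. This proves (8.1).

*Step 2 (Continuation to infinite time).* Move $t_n$ to zero. Denote the solution on $(0,1)$ by $\mathbf z^*=(U^*,q^*,\eta^*)$ and its initial state by $(X_*,U_*)$. In this step all constants depend only on $\mu$ and $g$.

Let $\zeta$ be smooth, with $\zeta(0)=1$ and $\zeta=0$ for $t\ge1/2$. For $\mathbf z\in\mathcal Y_R$, let $\Lambda_\infty(\mathbf z)$ be the sum of $\zeta\mathbf z^*$ and the solution from Proposition 5.3 with
$$(\ell,r)=\mathcal Q_\infty(\mathbf z)-\zeta\mathcal Q_\infty(\mathbf z^*)-(\zeta'U^*,0),\qquad a=-\zeta'\eta^*.$$
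These data are admissible, since $r(0)=0$ and $\int_\Omega V^*=0$. The triple $\Lambda_\infty(\mathbf z)$ has the prescribed initial values and solves (5.5) with right-hand sides $\mathcal Q_\infty(\mathbf z)$ and $0$.

For $\sigma\le R\le1$, Proposition 5.3, Lemma 6.3 and (6.1) give
$$|||\Lambda_\infty(\mathbf z)|||\le C_1(\sigma+R^2),\qquad|||\Lambda_\infty(\mathbf z)-\Lambda_\infty(\mathbf z')|||\le C_1R\,|||\mathbf z-\mathbf z'|||,$$
with $C_1\ge1$. The same construction with $(\ell,r)=0$ shows that $\mathcal Y_{C_1\sigma}$ is not empty.

By (8.1), we can fix $n$ so that $\sigma$ is as small as we wish for all small $\varepsilon$. In particular we may assume $4C_1^2\sigma<1$. Then $\Lambda_\infty$ is a contraction of $\mathcal Y_R$ with $R=2C_1\sigma$. Its fixed point continues the solution to all times, and
$$\|F-\mathrm{Id}\|_{\mathbb M(0,\infty)}\lesssim\sigma.\tag{8.2}$$
The surface is therefore a graph, by the argument of Section 8.2.

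The finiteness of $|||\mathbf z|||$ and the equation for $\eta$ give $\sum_{j,k}\|\eta_k\|_{H^1(j,j+1)}<\infty$. So $\eta(t)\to0$ uniformly. Since $h_\varepsilon$ has mean one, $h_\varepsilon(t)\to1$ uniformly.

*Step 3 (Uniqueness).* Up to time $t_n$, uniqueness is part of Theorem 4.2. Suppose that our solution $(U,p)$ and another one $(U',p')$ agree up to some time $t'\ge t_n$. On $I=(t',t'+\delta)$, their difference $\mathbf y$ satisfies
$$L_{\mathrm{Id}}\mathbf y=(L_{\mathrm{Id}}-L_A)\mathbf y+(L_{A'}-L_A)(U',p').$$
As $\delta\to0$, the norm of $(U',p')$ in $\mathbb U(I)\times\mathbb G(I)$ tends to $\sum_k\|U_k(t')\|\lesssim\sigma$. Proposition 5.1, Lemma 3.1 and (8.2) thus give $\|\mathbf y\|_{\mathbb E_1(I)}\lesssim\sigma\|\mathbf y\|_{\mathbb E_1(I)}$ for small $\delta$. Hence $\mathbf y=0$, and (a) is proved.

*Step 4 (Uniform convergence).* For each sufficiently large $n$, Theorem 4.2 gives convergence on $[0,t_n]$. For $t\ge t_n$, (8.2) gives $\|h_\varepsilon(t)-1\|_{L^\infty}\lesssim\sigma$. Moreover, $\sup_{t\ge t_n}\|h(t)-1\|_{L^\infty}\to0$ by Proposition 4.1(b). Letting first $\varepsilon\to0$ and then $n\to\infty$ proves (b), by (8.1). ∎
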